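# A Bézout inequality for Betti numbers, and the sharp constant in the Milnor–Thom bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V\subsetneq\mathbb C^n$ be defined by any number of polynomials of degree at most $d$. We prove that $\sum_i b_i(V)/\binom{n-1}{i}\le d^n$, with coefficients in any field. This answers a question of Wan and Zhang in characteristic zero. It also shows that the optimal leading constant in the Oleinik–Petrovskii–Thom–Milnor bound for the mod 2 Betti numbers of real algebraic sets is $\binom{n-1}{\lfloor (n-1)/2\rfloor}$. Finally, we prove that the total Betti number of any complex projective hypersurface is at most that of a smooth one of the same degree, plus $1$ in odd dimension.

## 1. Introduction

For a field $\Lambda$, put $b_i(X;\Lambda)=\dim H^i(X;\Lambda)$ and $b(X;\Lambda)=\sum_i b_i(X;\Lambda)$. Let $b_c$ be the same sum for cohomology with compact supports. We ask how large these numbers can be when $X$ is defined by $r$ polynomials of degree at most $d$ in $n$ variables, with no hypothesis on its singularities.

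### Known results

*Real algebraic sets.* Oleinik–Petrovskii, Thom and Milnor [OP, Th, Mi] obtained the bound $d(2d-1)^{n-1}$. Building on [BLR], Basu and Rizzie [BR] improved this over $\mathbb F_2$ to $\frac12(1+(2d-1)^n)$. Both bounds have leading term $2^{n-1}d^n$. For $r\le n$, they also proved a bound with leading term $\sum_{j=1}^r2^j\binom rj\binom{n-1}{j-1}d^n$.

*Affine varieties.* For $\ell$-adic cohomology in any characteristic, Wan and Zhang [WZ], improving on Katz [Ka], proved
$$b_c\le 3^r\tbinom{n+r-1}{r-1}(2d+1)^n .$$
For set-theoretic complete intersections they proved $b_c\le\binom{n-1}{r-1}(d+1)^n$. They asked [WZ, §1.2] whether the maximum of $b_c$ over all systems of $r$ equations is asymptotic to $C(n,r)\,d^n$, where
$$C(n,r)=\max_{1\le j\le \min(r,n)}\binom{n-1}{j-1}.$$

*Projective hypersurfaces.* Maxim, Păunescu and Tibăr [MPT] showed that the middle Betti number of a hypersurface in $\mathbb P^n$ is at most that of a smooth one. They bounded the higher Betti numbers, which can increase under degeneration, by vanishing cohomology. The total Betti number was known to be at most $d^n+O_n(d^{n-1})$; see [PZZ, §1].

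### New results

**Theorem A.** *Let $V\subsetneq\mathbb C^n$ be the zero set of $r$ polynomials of degree at most $d$, where $d\geq1$. For every field $\Lambda$,*
$$\sum_{i=0}^{n-1}\frac{b_i(V;\Lambda)}{\binom{n-1}{i}}\le d^n. \tag{1}$$
*Moreover, $b(V;\Lambda)$ and $b_c(V;\Lambda)$ are both at most $C(n,r)\,d^n$.*

For finite $V$, (1) is Bézout's inequality. A general complete intersection of codimension $j$ has $b_{n-j}=\binom{n-1}{j-1}d^n+O_n(d^{n-1})$. So no denominator in (1) can be decreased, and $C(n,r)$ is optimal. This answers the question of Wan and Zhang in characteristic zero. We do not settle it in positive characteristic.

**Theorem B.** *If $X\subset\mathbb R^n$ is the zero set of $r$ real polynomials of degree at most $d$, then*
$$b(X;\mathbb Q)\le b(X;\mathbb F_2)\le C(n,r)\,d^n\le\binom{n-1}{\lfloor (n-1)/2\rfloor}d^n .$$
*For fixed $n$ and $r$, the maximum of $b(X;\mathbb F_2)$ is $(C(n,r)+o(1))\,d^n$ as $d\to\infty$.*

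For $n=2,3,4,5$ and unrestricted $r$, the optimal constants are therefore $1,2,3,6$, in place of $2,4,8,16$. The new bound is smaller than $\frac12(1+(2d-1)^n)$ whenever $d\ge n\ge2$. When $d$ is small compared with $n$, the older bound can be better.

For hypersurfaces we also determine the lower-order terms.

**Theorem C.** *Let $V\subset\mathbb{P}^n_{\mathbb C}$ be the zero set of a nonzero form of degree $d\ge2$, and let $V^{\rm sm}$ be a smooth hypersurface of degree $d$. For every prime $p\mid d$,*
$$b(V;\mathbb Q)\le b(V;\mathbb F_p)\le b(V^{\rm sm};\mathbb Q)+\begin{cases}0&\text{if $\dim V$ is even,}\\ 1&\text{if $\dim V$ is odd.}\end{cases}$$

The term $1$ is needed for a pair of hyperplanes and for a triangle of lines. We do not decide whether it is needed when $d\ge4$.

### Method

As in [MPT, WZ], we use perverse sheaves. We discard general equations one at a time. Each step adds a residual variety that moves in a family. The main new estimate, Proposition 3.2, says that a definite fraction of its characteristic cycle must move with it, and so cannot come from the original variety. These estimates combine by Pascal's rule. The form of (1) was suggested by the theorem of Björner and Kalai on Betti numbers of simplicial complexes [BK].

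The proof of Theorem C is independent and uses the Seifert form modulo $p$.

## 2. Polar degrees of perverse sheaves

All complexes are algebraically constructible, with coefficients in $\Lambda$. Let $\check{\mathbb P}^n$ be the dual projective space, and let $h,\check h$ be the two hyperplane classes on $\mathbb P^n\times\check{\mathbb P}^n$. The incidence divisor
$$I=\{(x,\xi):\xi(x)=0\}=\mathbb P(T^*\mathbb P^n)$$
has class $h+\check h$.

For a complex $K$ on $\mathbb P^n$, let $\operatorname{cc}(K)$ be its projectivized characteristic cycle, an $(n-1)$-cycle on $I$. Define
$$\delta_k(K)=\operatorname{cc}(K)\cdot h^{n-k}\check h^{k-1}\qquad(1\le k\le n).$$
The push-forward of $\operatorname{cc}(K)$ to $\check{\mathbb P}^n$ is a divisor $\operatorname{Disc}(K)$ of degree $\delta_n(K)$. For a general flag of linear subspaces, put
$$a_k(K)=(-1)^{n-k}\chi_c(\mathbb P^k\setminus\mathbb P^{k-1},K)\qquad(0\le k\le n).$$

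We use the following standard consequences of stratified Morse theory; see [Sc, MS].

1. The cycle $\operatorname{cc}(K)$ depends only on the function $x\mapsto\chi(K_x)$. It is additive in exact triangles and invariant under Verdier duality. With our sign convention, it is effective when $K$ is perverse.
2. For a general linear subspace $L\cong\mathbb P^m$, the operation $K\mapsto K|_L[m-n]$ preserves perversity and short exact sequences of perverse sheaves. It also preserves $\delta_k$ and $a_k$ for $k\le m$.
3. Counting vanishing cycles in a general pencil of hyperplanes of $\mathbb P^k$ gives the Plücker formula
$$\delta_k(K)=a_k(K)+a_{k-1}(K). \tag{2}$$

**Lemma 2.1.** *Let $K$ be a perverse sheaf supported on a proper subvariety of $\mathbb P^n$. Let $\mathbb A^n$ be the complement of an arbitrary hyperplane $H_\infty$. Then $H^{-i}(\mathbb A^n,K)$ and $H^i_c(\mathbb A^n,K)$ have dimension at most $\delta_{n-i}(K)$ for $0\le i\le n-1$, and vanish for other $i$.*

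*Proof.* By duality it suffices to treat ordinary cohomology. We use induction on $n$; for $n=0$ we have $K=0$.

Choose a Whitney stratification adapted to $K$ and $H_\infty$, and a general linear function $\ell$ on $\mathbb A^n$. The axis $A$ of the pencil $\{\ell=c\}$ is transverse, inside $H_\infty$, to the strata of $H_\infty$. So $\ell$ extends to a proper map $\mathbb A^n\sqcup(A\times\mathbb C)\to\mathbb C$ that is a stratified submersion along $A\times\mathbb C$. There are therefore no vanishing cycles at infinity.

In $\mathbb A^n$, the function $\ell$ has finitely many stratified critical points, all Morse. For general $c$, the groups $H^*(\mathbb A^n,\ell^{-1}(c);K)$ are thus concentrated in degree $0$. Their dimension is the number of critical points, weighted by the multiplicities in $\operatorname{cc}(K)$.

These points are isolated in the intersection of $\operatorname{cc}(K)$ with $\mathbb P^n\times(\text{the pencil})$. Isolated intersections persist when the pencil is moved to general position, so their weighted number is at most $\delta_n(K)$. The closure of $\ell^{-1}(c)$ is a general hyperplane. Fact 2, induction and the exact sequence of the pair finish the proof. ∎

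## 3. The moving part of a residual variety

Let $f_1,\dots,f_j,g$ be nonzero forms of degree $d$, with common zero set $B\subset\mathbb P^n$. Put
$$\tau=(f_1/g,\dots,f_j/g):\{g\ne0\}\longrightarrow\mathbb A^j,\qquad R_t=\tau^{-1}(t).$$
The $j$ forms $f_i-t_ig$ have zero set $B\sqcup R_t$. For general $t$, the variety $R_t$ is either empty or smooth and affine of pure dimension $n-j$. Let $M_t$ be the extension by zero of $\Lambda_{R_t}[n-j]$ to $\mathbb P^n$. It is perverse, because the inclusion of $R_t$ is an affine immersion.

Work on $\mathbb C^{n+1}$ at a point $x$ over $R_t$. The covectors $\mathrm d\tau_i$ are independent and annihilate the vector $x$, whereas $\mathrm d\log g$ takes the value $d$ on $x$. Hence the pairs $([x],[\xi])$ with $[x]\in R_t$ and
$$\xi=y_0\,\mathrm d\log g+\sum_{i=1}^jy_i\,\mathrm d\tau_i \tag{3}$$
form a subvariety of $\mathbb P^n\times\check{\mathbb P}^n$ isomorphic to $R_t\times\mathbb P^j$. On it we have $\xi(x)=d\cdot y_0$. Let $Y_t$ be its closure, which has pure dimension $n$ if it is nonempty.

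We use Ginsburg's theorem [Gi, Theorem 3.2] in the following form. Let $g$ be a regular function on a smooth variety, and let $R$ be a smooth closed subvariety of $\{g\ne0\}$. Then the characteristic cycle of the direct image of $\mathbb C_R[\dim R]$ is the divisor $\{s=0\}$ on the closure of the family $T_R^*+s\,\mathrm d\log g$.

By Fact 1, the same holds for extension by zero, over any $\Lambda$. Apply this on $\mathbb C^{n+1}\setminus0$, where $s=y_0=\xi(x)/d$. We obtain an equality of cycles
$$\operatorname{cc}(M_t)=Y_t\cdot I. \tag{4}$$

Set $e_k=Y_t\cdot h^{n-k}\check h^k$. By (4), $\delta_k(M_t)=e_k+e_{k-1}$. Also $e_0=a_0(M_t)$, since both equal $1$ if $j=0$ and $0$ otherwise. Comparison with (2) gives
$$a_k(M_t)=Y_t\cdot h^{n-k}\check h^k. \tag{5}$$

The next lemma is a weak form of Green's hyperplane restriction theorem [Gr], with vector coefficients.

**Lemma 3.1.** *Let $j\ge1$, let $E$ be a complex vector space, and let $W\subset E\otimes\mathbb C[y_0,\dots,y_j]_s$ be a finite-dimensional subspace. The restriction of $W$ to a general hyperplane $\Pi\subset\mathbb C^{j+1}$ has dimension at least $\frac{j}{s+j}\dim W$.*

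*Proof.* We may assume that $E$ is finite-dimensional and Hermitian. Give the forms of degree $s$ a $U(j+1)$-invariant Hermitian product. Let $P_\Pi$ be the orthogonal projection whose kernel consists of the forms vanishing on $\Pi$. By Schur's lemma, its average over $\Pi$ is the scalar
$$\tbinom{s+j-1}{s}\big/\tbinom{s+j}{s}=\tfrac j{s+j}.$$
For an orthonormal basis $(w_\alpha)$ of $W$, the sum $\sum_\alpha\|(1\otimes P_\Pi)w_\alpha\|^2$ thus has average $\frac j{s+j}\dim W$. This sum is at most the rank of $1\otimes P_\Pi$ on $W$, which is the rank of restriction to $\Pi$. That rank is maximal for general $\Pi$. ∎

**Proposition 3.2.** *Let $j\ge1$. Let $Z$ be a perverse sheaf, independent of $t$, that embeds in $M_t$ for all general $t$. Then, for general $t$ and $1\le k\le n$,*
$$\delta_k(M_t/Z)\ge\frac jk\,a_k(M_t).$$

*Proof.* Restricting the forms to a general $\mathbb P^k$ reduces us to $k=n$, by Fact 2. We may assume $a_n(M_t)>0$.

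Let $T\subset\mathbb A^j$ be a dense open set over which $\tau$ is smooth. The varieties $R_t\times\mathbb P^j$ form a family $\tau^{-1}(T)\times\mathbb P^j$. Let $\mathcal Y$ be the normalization of its closure in $\mathbb P^n\times\check{\mathbb P}^n\times T$. It is irreducible of dimension $n+j$. By (5), the projection $q:\mathcal Y\to\check{\mathbb P}^n$ is dominant. We also write $I$ for the pull-back of the incidence divisor to $\mathcal Y$.

Consider the rational functions $\eta_i=y_i/y_0$ on $\mathcal Y$. Let $\mathcal P$ be their common polar divisor, that is, the least effective divisor with $\operatorname{div}(\eta_i)+\mathcal P\ge0$ for all $i$. Shrinking $T$, we may assume that every component of $\mathcal P$ dominates $T$.

**Step 1: $\mathcal P\le I$.** Let $D$ be a prime divisor dominating $T$. Work near a general point of $D$, where $\mathcal Y$ and $D$ are smooth over $T$. Choose holomorphic nowhere-zero lifts $x$ and $\xi$ of the two projections. Then $y_0=\xi(x)/d$ is a local equation for $I$. Pulling back (3) gives an identity of $1$-forms on $\mathcal Y$:
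$$\frac{\xi(\mathrm dx)}{y_0}=\mathrm d\log g(x)+\sum_i\eta_i\,\mathrm dt_i .$$

Let $v$ be a holomorphic vector field that lifts $\partial/\partial t_i$ and is tangent to $D$. Evaluating on $v$ gives
$$\eta_i=\frac{\xi(vx)}{y_0}-\frac{v(g(x))}{g(x)}. \tag{6}$$
The function $g(x)$ is a unit times a power of a local equation of $D$. Since $v$ is tangent to $D$, the last term of (6) is holomorphic. So $y_0\eta_i$ is holomorphic, as required.

**Step 2: no component of $\mathcal P$ maps onto $\Delta\times T$ for a hypersurface $\Delta\subset\check{\mathbb P}^n$.** Suppose that a prime divisor $D$ maps onto $\Delta\times T$. The dimensions agree, so this map is a local isomorphism at a general point of $D$.

Choose local coordinates $(z,w_1,\dots,w_{n-1})$ on $\check{\mathbb P}^n$ with $\Delta=\{z=0\}$. Since $q$ is dominant, $z\circ q=u^m$ for some local equation $u$ of $D$ and some $m\ge1$. Then $(u,w,t)$ are local coordinates on $\mathcal Y$.

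Take $v=\partial/\partial t_i$ in these coordinates, and take the lift $\xi$ to be a function of $(z,w)$. Then $v\xi=0$, so
$$\frac{\xi(vx)}{y_0}=\frac{v(\xi(x))}{y_0}=d\cdot\frac{v(y_0)}{y_0}.$$
This is holomorphic because $v$ is tangent to $D$. By (6), no $\eta_i$ has a pole along $D$.

**Step 3: an upper bound for the polar divisor.** Fix a general $t$. The fibre $\mathcal Y_t$ is the normalization of $Y_t$, and $\mathcal P_t$ is the common polar divisor of the $\eta_i$ on it. By Step 1 and (4),
$$q_*\mathcal P_t\le\operatorname{Disc}(M_t).$$
We also have $\operatorname{Disc}(Z)\le\operatorname{Disc}(M_t)$, because $M_t/Z$ is perverse.

The divisor $\operatorname{Disc}(Z)$ does not depend on $t$. By Step 2, it has no component in common with $q_*\mathcal P_t$. Hence $q_*\mathcal P_t+\operatorname{Disc}(Z)\le\operatorname{Disc}(M_t)$. Taking degrees,
$$\mathcal P_t\cdot\check h^{n-1}\le\delta_n(M_t/Z). \tag{7}$$

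**Step 4: a lower bound for the polar divisor.** Let $\Pi=\{\sum c_iy_i=0\}$ be a very general hyperplane, and let $G$ be the closure of $R_t\times\mathbb P(\Pi)$ in $\mathcal Y_t$. The divisor $\operatorname{div}(c_0+\sum_{i\ge1}c_i\eta_i)+\mathcal P_t$ is effective and contains $G$. Since $\check h$ is nef,
$$G\cdot\check h^{n-1}\le\mathcal P_t\cdot\check h^{n-1}. \tag{8}$$

On $R_t\times\mathbb P^j$, the bundle $\mathcal O(\check h)$ is $N\boxtimes\mathcal O(1)$ for a line bundle $N$ on $R_t$. Therefore
$$H^0(\mathcal Y_t,\mathcal O(s\check h))\subset H^0(R_t,N^{\otimes s})\otimes\mathbb C[y_0,\dots,y_j]_s .$$
Lemma 3.1 gives, for every $s$,
$$h^0(G,\mathcal O(s\check h))\ge\frac j{s+j}\,h^0(\mathcal Y_t,\mathcal O(s\check h)).$$

Let $s\to\infty$, and apply asymptotic Riemann–Roch for nef line bundles [La, Corollary 1.4.41] to the components of $G$ and $\mathcal Y_t$. Using (5), we get
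$$\frac{G\cdot\check h^{n-1}}{(n-1)!}\ge j\,\frac{a_n(M_t)}{n!}.$$
Together with (7) and (8), this proves the proposition. ∎

## 4. Proofs of Theorems A and B

Discard any zero polynomials, and homogenize the others to degree exactly $d$. Let $V_r\subset\mathbb P^n$ be their zero set, so that $V=V_r\cap\mathbb A^n$.

Given $V_{j+1}$, defined by $j+1$ nonzero forms, apply Section 3 with $B=V_{j+1}$. For general $t$, put $V_j=B\sqcup R_t$ and $M_j=M_t$. This gives a chain
$$V_r\subset V_{r-1}\subset\dots\subset V_0=\mathbb P^n$$
and exact triangles
$$M_j[j-n]\longrightarrow\Lambda_{V_j}\longrightarrow\Lambda_{V_{j+1}}\xrightarrow{+1}.$$

The sheaves $\Lambda_{V_j}$ and $\Lambda_{V_{j+1}}$ therefore have the same perverse cohomology outside degrees $n-j-1$ and $n-j$. By induction on $j$, we get ${}^p\mathcal H^i(\Lambda_{V_j})=0$ for $i<n-j$. Define
$$Z_j={}^p\mathcal H^{n-j}(\Lambda_{V_j}),\qquad \Gamma_j={}^p\mathcal H^{n-j}(\Lambda_{V_r}).$$
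For $0\le j<r$ we obtain exact sequences of perverse sheaves
$$0\to Z_{j+1}\to M_j\to Z_j\to\Gamma_j\to0. \tag{9}$$
Here $Z_{j+1}$ does not depend on the parameter $t$ used to define $V_j$.

Put $r'=\min(r,n)$. A sheaf supported in dimension at most $n-1$ has perverse cohomology only in degrees $0,\dots,n-1$. So $\Gamma_j=0$ unless $1\le j\le r'$.

**Theorem 4.1.** *With this notation,*
$$\sum_{j=1}^{r'}\ \sum_{i=0}^{n-j}\frac{\binom{n-j}{i}}{\binom{i+j-1}{i}}\,\delta_{i+j}(\Gamma_j)\le d^n. \tag{10}$$

*Proof.* For $1\le j\le r'$ and $0\le i\le n-j$, set
$$z_j(i)=\frac{\delta_{i+j}(Z_j)}{\binom{i+j-1}{i}},\qquad \gamma_j(i)=\frac{\delta_{i+j}(\Gamma_j)}{\binom{i+j-1}{i}},\qquad w_j(i)=z_j(i)-\gamma_j(i).$$
These numbers are nonnegative, because $\Gamma_j$ is a quotient of $Z_j$.

For $j=0$, the variety $Y_t$ of Section 3 is the graph of the gradient map of a form of degree $d$. By (5) and Bézout's theorem, $a_k(M_0)\le(d-1)^k$. Since $Z_1\subset M_0$, formula (2) gives
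$$z_1(i)\le d(d-1)^i. \tag{11}$$

Now let $1\le j<r'$ and $j+1\le k\le n$. Put $W=M_j/Z_{j+1}$, which by (9) is the kernel of $Z_j\to\Gamma_j$. By (2) and Proposition 3.2,
$$\delta_k(Z_{j+1})+\delta_k(W)=a_k(M_j)+a_{k-1}(M_j)\le\frac kj\,\delta_k(W)+\frac{k-1}j\,\delta_{k-1}(W).$$
Equivalently,
$$j\,\delta_k(Z_{j+1})\le(k-j)\,\delta_k(W)+(k-1)\,\delta_{k-1}(W).$$
Divide by $j\binom{k-1}{j}=(k-j)\binom{k-1}{j-1}=(k-1)\binom{k-2}{j-1}$, and put $i=k-j-1$. The result is
$$z_{j+1}(i)\le w_j(i+1)+w_j(i). \tag{12}$$

Let $\Phi_j=\sum_i\binom{n-j}iz_j(i)$. By (12) and Pascal's rule,
$$\Phi_{j+1}\le\sum_i\binom{n-j}iw_j(i)=\Phi_j-\sum_i\binom{n-j}i\gamma_j(i).$$
At the last index we have $\sum_i\binom{n-r'}i\gamma_{r'}(i)\le\Phi_{r'}$. Adding these inequalities bounds the left side of (10) by $\Phi_1$. By (11),
$$\Phi_1\le d\sum_i\binom{n-1}i(d-1)^i=d^n. \qquad∎$$

Equality holds in (10) for every smooth complete intersection of forms of degree $d$. In codimension $j$, its polar degrees are $\delta_{i+j}=\binom{i+j-1}{i}d^j(d-1)^i$.

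**Proof of Theorem A.** The perverse cohomology spectral sequence and Lemma 2.1 give
$$b_i(V;\Lambda)\le\sum_j\dim H^{i+j-n}(\mathbb A^n,\Gamma_j)\le\sum_{j\le n-i}\delta_{i+j}(\Gamma_j).$$
In the same way, $b_c(V;\Lambda)\le\sum_{i,j}\delta_{i+j}(\Gamma_j)$. Only terms with $i\ge0$ occur. Indeed, $Z_j$ is supported on the boundary of the residual variety $V_{j-1}\setminus V_j$. So $Z_j$ and its quotient $\Gamma_j$ are supported in dimension at most $n-j$, and $\delta_k(\Gamma_j)=0$ for $k<j$.

For $i+j\le n$ and $j\le r'$ we have $\binom{n-j}i\ge1$, and
$$\binom{i+j-1}i\le\binom{n-1}i,\qquad \binom{i+j-1}{i}\le\binom{n-1}{j-1}\le C(n,r).$$
All assertions now follow from (10). ∎

**Proof of Theorem B.** We may assume $X\ne\mathbb R^n$. Let $V$ be the complex zero set of the same polynomials. Intersecting with a large closed ball preserves the homotopy types of $X$ and $V$. Smith's inequality for complex conjugation then gives $b(X;\mathbb F_2)\le b(V;\mathbb F_2)$, and Theorem A applies. The inequality for rational coefficients follows from the universal coefficient theorem.

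For sharpness, choose $j\le\min(r,n)$ with $\binom{n-1}{j-1}=C(n,r)$. Bertrand [Be], following Itenberg and Viro, constructs nonsingular real complete intersections $X_d\subset\mathbb P^n$ of $j$ hypersurfaces of degree $d$ such that
$$b(X_d(\mathbb R);\mathbb F_2)\sim b(X_d(\mathbb C);\mathbb F_2)\sim\tbinom{n-1}{j-1}d^n.$$
By Smith's inequality, a general real hyperplane section of $X_d(\mathbb R)$ has total Betti number $O_n(d^{n-1})$. By the exact sequence with compact supports and Poincaré duality, removing this section changes the total by $O_n(d^{n-1})$. This gives the required affine examples. ∎

**Two further consequences.** First, decompose $\mathbb P^n$ into affine spaces along a general flag. Theorem A then bounds the total Betti number of any proper subvariety cut out by $r$ forms of degree at most $d$ by $C(n,r)(d+d^2+\dots+d^n)$.

Second, (11) and (12) imply $z_j(i)\le d^j(d-1)^i$. So in Theorem A both $b$ and $b_c$ are also at most $\sum_{k=1}^nd(2d-1)^{k-1}$. This is the better estimate when $d$ is small and $n,r$ are large.

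## 5. Proof of Theorem C

In this section, homology and cohomology have coefficients in $\mathbb F_p$, where $p\mid d$. Let $G$ be the group of $d$-th roots of unity.

Write $V=\{f=0\}$ in general coordinates. Let $f_m$ be the restriction of $f$ to the first $m+1$ coordinates, and put
$$F_m=\{f_m=1\}\subset\mathbb C^{m+1},\qquad U_m=F_m/G=\mathbb P^m\setminus\{f_m=0\}.$$
Let $U_m^{\rm sm}$ be the corresponding spaces for a nonsingular form. The space $U_1$ is a sphere with at most $d$ punctures, so $b(U_1)\le d=b(U_1^{\rm sm})$.

**Proposition 5.1.** *For $2\le m\le n$,*
$$b(U_m)-b(U_{m-1})\le b(U^{\rm sm}_m)-b(U^{\rm sm}_{m-1}).$$
*The inequality is strict if the classifying map of the covering $F_m\to U_m$ induces the zero map $H_m(U_m)\to H_m(BG)$.*

*Proof.* **Step 1: cells.** Write points of $\mathbb C^{m+1}$ as $(x,z)$ with $x\in\mathbb C^m$. The general linear function $z:F_m\to\mathbb C$ has no vanishing cycles at infinity, as in Lemma 2.1. Its critical points are nondegenerate and have distinct values. The fibre over $0$ is the regular fibre $F_{m-1}$. The critical points form free $G$-orbits, say $\mu$ of them.

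In the $z^d$-plane, join $0$ to the $\mu$ critical values by simple paths that meet only at $0$. Choose their initial directions to have arguments $0<\theta_1<\dots<\theta_\mu<\pi$. Lift the $a$-th path to the $z$-plane with initial argument $\theta_a/d$. Let $D_a\subset F_m$ be its Lefschetz thimble, and let $\Delta_a=\partial D_a\subset F_{m-1}$.

Up to equivariant homotopy, $F_m$ is obtained from $F_{m-1}$ by attaching the $G$-translates of the $D_a$. So $U_m$ is obtained from $U_{m-1}$ by attaching $\mu$ cells of dimension $m$ along the images of the $\Delta_a$; compare [DP]. If these images span a subspace of dimension $\rho$ in $H_{m-1}(U_{m-1})$, then
$$b(U_m)-b(U_{m-1})=\mu-2\rho. \tag{13}$$

**Step 2: the Seifert form.** For $(m-1)$-cycles $\alpha,\beta$ in $F_{m-1}$, let $S(\alpha,\beta)$ be the linking number in $S^{2m-1}$ of the radial projections of $\alpha$ and $e^{i\theta}\beta$, where $0<\theta<2\pi/d$. This defines a $G$-invariant bilinear form on homology, independent of $\theta$. We claim that the matrix $S(\Delta_a,\Delta_b)$ is triangular with diagonal entries $\pm1$.

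The map $(x,z)\mapsto u=x/z$ from $F_m\setminus F_{m-1}$ to $\mathbb C^m$ is a local isomorphism, and $z^d=1/f_m(u,1)$. Compactify $\mathbb C^m$ to a ball by adding the sphere at infinity. The thimble $D_a$ gives an $m$-chain $A_a$ in this ball. Its boundary is the radial projection of $e^{-i\theta_a/d}\Delta_a$.

Distinct chains $A_a$ are disjoint: their interiors lie over disjoint paths, and $\arg f_{m-1}$ takes different values on their boundaries. Hence $S(\Delta_a,\Delta_b)=0$ for $a>b$.

Now push the $a$-th path slightly off itself, fixing its endpoints and changing its direction at both ends. The new chain meets $A_a$ only at the critical point. There, in Morse coordinates, the two chains are the transverse planes $\mathbb R^m$ and $e^{i\varphi}\mathbb R^m$, with $\varphi\ne0$ small. So $S(\Delta_a,\Delta_a)=\pm1$, which proves the claim.

**Step 3: comparison with a nonsingular form.** Let $K$ be the intersection of $F_{m-1}$ with a large closed ball. It contains the $\Delta_a$ and is equivariantly homotopy equivalent to $F_{m-1}$.

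Choose a nonsingular form $f'$ close to $f_{m-1}$, and put $F'=\{f'=1\}$ and $U'=F'/G$. Using the principal root, define
$$\kappa:K\to F',\qquad \kappa(x)=f'(x)^{-1/d}x.$$
This map is equivariant and close to the inclusion of $K$ in $\mathbb C^m$. So it preserves the numbers $S(\Delta_a,\Delta_b)$.

The reduced homology of $F'$ is $A=H_{m-1}(F')$, of dimension $(d-1)^m$. By Step 2, the classes $\kappa\Delta_a$ form a basis of a subspace $C\subset A$ on which $S$ is nondegenerate. Let $C_0\subset C$ consist of the sums $\sum c_a\kappa\Delta_a$ for which $\sum c_a\Delta_a$ maps to zero in $H_{m-1}(U_{m-1})$. It has codimension $\rho$ in $C$, so
$$\mu-2\rho\le\operatorname{rank}(S|_{C_0}). \tag{14}$$

Let $N=\sum_{\zeta\in G}\zeta_*$ act on $A$. Its rank $\nu$ depends only on $m,d,p$, since the Milnor fibres of nonsingular forms are equivariantly diffeomorphic. The map $N$ is projection to $H_{m-1}(U')$ followed by transfer, so $C_0\subset\ker N$.

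We have $S(N\alpha,\beta)=S(\alpha,N\beta)$. We also have $N^2=dN=0$, because $p\mid d$. So $\operatorname{im}N$ lies in the radical of $S|_{\ker N}$, and
$$\operatorname{rank}(S|_E)\le\dim E-\nu\qquad\text{whenever }\operatorname{im}N\subset E\subset\ker N. \tag{15}$$
Taking $E=\ker N$ in (15) and using (14) gives
$$\mu-2\rho\le(d-1)^m-2\nu. \tag{16}$$

If $f$ is nonsingular, we can take $f'=f_{m-1}$. Then $\mu=(d-1)^m$ and $C=A$. The transfer is injective in degree $m-1$, since $U'$ has the homotopy type of an $(m-1)$-dimensional complex. Thus $\rho=\nu$, and (16) is an equality. By (13), this proves the first assertion.

**Step 4: strictness.** Let $\sigma$ generate $G$, and put $E=(\sigma-1)A$. Since $p\mid d$, the polynomial $1+\sigma+\dots+\sigma^{d-1}$ is divisible by $\sigma-1$ over $\mathbb F_p$. So $\operatorname{im}N\subset E\subset\ker N$.

Embed $F'$ in a contractible free $G$-complex $EG$. The homology of $(EG,F')$ is $A$, concentrated in degree $m$. Hence $H_m(BG,U')$ is the space of coinvariants $A/E$. Since $H_m(U')=0$, there is an exact sequence
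$$0\to H_m(BG)\to A/E\to H_{m-1}(U').$$
Here $H_m(BG)=\mathbb F_p$. So some class outside $E$ projects to zero in $H_{m-1}(U')$, and therefore $E\ne\ker N$.

Extend $\kappa$ equivariantly over the attached thimbles to a map into $EG$. Its quotient represents the classifying map of $U_m$. In relative homology, it sends the cell $D_a$ to the class of $\kappa\Delta_a$ in $A/E$.

If $\sum c_a\kappa\Delta_a\in C_0$, then $\sum c_aD_a\in H_m(U_m,U_{m-1})$ comes from $H_m(U_m)$. When $H_m(U_m)\to H_m(BG)$ is zero, its image in $A/E$ therefore vanishes. Thus $C_0\subset E\subsetneq\ker N$. By (14) and (15), inequality (16) is strict. ∎

**End of the proof of Theorem C.** Put $U=U_n$. Let $e\ge1$ be the least integer such that $h^e=0$ in $H^*(U)$, where $h$ is the hyperplane class. The map $H^*(\mathbb P^n)\to H^*(U)$ has rank $e$. Alexander duality and the exact sequence of the pair $(\mathbb P^n,U)$ give
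$$b(V)=b(U)+n+1-2e. \tag{17}$$

The line bundle associated with the covering $F_n\to U$ is $\mathcal O(-1)|_U$. So $h|_U$ is, up to sign, the pull-back of the periodicity class in $H^2(BG)$. Multiplication by this class is an isomorphism $H^i(BG)\to H^{i+2}(BG)$ for all $i\ge0$.

Consequently, the classifying map of $U$ vanishes on $H^m$, and hence on $H_m$, for every $m\ge2e$. The same holds for its restriction to $U_m$. Summing Proposition 5.1 over $m$ gives
$$b(U)\le b(U_n^{\rm sm})-\max(0,\,n+1-2e).$$
By (17), it follows that $b(V)\le b(U_n^{\rm sm})$.

For a nonsingular form, $F_n$ is $(n-1)$-connected, so $H^i(BG)\to H^i(U_n^{\rm sm})$ is injective for $i\le n$. Also $H^i(U_n^{\rm sm})=0$ for $i>n$. Hence $e=\lfloor n/2\rfloor+1$ in this case. By (17), $b(U_n^{\rm sm})$ equals $b(V^{\rm sm})$ for odd $n$, and $b(V^{\rm sm})+1$ for even $n$.

The integral cohomology of $V^{\rm sm}$ is free. The universal coefficient theorem now gives both inequalities of Theorem C. ∎

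## References

- **[Be]** B. Bertrand, *Asymptotically maximal families of hypersurfaces in toric varieties*, Geom. Dedicata 118 (2006); arXiv:math/0504482.
- **[BK]** A. Björner, G. Kalai, *An extended Euler–Poincaré theorem*, Acta Math. 161 (1988).
- **[BLR]** R. Benedetti, F. Loeser, J.-J. Risler, *Bounding the number of connected components of a real algebraic set*, Discrete Comput. Geom. 6 (1991).
- **[BR]** S. Basu, A. Rizzie, *Multi-degree bounds on the Betti numbers of real varieties and semi-algebraic sets and applications*, arXiv:1507.03958.
- **[DP]** A. Dimca, S. Papadima, *Hypersurface complements, Milnor fibers and higher homotopy groups of arrangements*, Ann. of Math. 158 (2003).
- **[Gi]** V. Ginsburg, *Characteristic varieties and vanishing cycles*, Invent. Math. 84 (1986).
- **[Gr]** M. Green, *Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann*, Lecture Notes in Math. 1389, Springer, 1989.
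- **[Ka]** N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).
- **[La]** R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
- **[Mi]** J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964).
- **[MPT]** L. Maxim, L. Păunescu, M. Tibăr, *Vanishing cohomology and Betti bounds for complex projective hypersurfaces*, Ann. Inst. Fourier 72 (2022), 1705–1731.
- **[MS]** L. Maxim, J. Schürmann, *Constructible sheaf complexes in complex geometry and applications*, in Handbook of Geometry and Topology of Singularities III, Springer, 2022.
- **[OP]** I. Petrovskii, O. Oleinik, *On the topology of real algebraic surfaces*, Izv. Akad. Nauk SSSR Ser. Mat. 13 (1949).
- **[PZZ]** X. Pan, D. Zhang, X. Zhang, *Asymptotic Betti bounds for hypersurfaces in a singular variety*, arXiv:2601.20179.
- **[Sc]** J. Schürmann, *Topology of Singular Spaces and Constructible Sheaves*, Birkhäuser, 2003.
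- **[Th]** R. Thom, *Sur l'homologie des variétés algébriques réelles*, in Differential and Combinatorial Topology, Princeton, 1965.
- **[WZ]** D. Wan, D. Zhang, *Betti number bounds for varieties and exponential sums*, arXiv:2501.12623.
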